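\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{esint}
\usepackage{hyperref}
\newcommand{\DI}{\mathcal{I}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sum}{\mathbf{S}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Labs}{\Lambda^{\mathrm{abs}}}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Dyadic triangular Hilbert transform without tiles]{Dyadic triangular Hilbert transform without time-frequency analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
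We give a short proof of the $L^p$ bounds of Kova\v{c}, Thiele, and Zorin-Kranich for the dyadic triangular Hilbert transform.
It rests on telescoping two explicit functions of matrices, a determinant and a resolvent.
Their structural hypothesis on one of the functions is never used, so the bounds hold for three arbitrary functions and all H\"older exponents $1<p_0,p_1,p_2<\infty$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}
The triangular Hilbert transform
\[
\mathrm{p.v.}\iiint_{\mathbb{R}^3} F_0(x,y)F_1(y,z)F_2(z,x)\,\frac{\mathrm{d}(x,y,z)}{x+y+z}
\]
encodes both the Carleson operator and the bilinear Hilbert transform.
Kova\v{c}, Thiele, and Zorin-Kranich \cite{KTZ15} introduced a dyadic model of this form and proved $L^p$ bounds for it when $F_0$ is essentially a function of one variable.
The purpose of this article is to give a simpler proof of their theorem.
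The relevant earlier arguments are the following.
\begin{enumerate}
\item The proof in \cite{KTZ15} decomposes the form into tiles and constructs time-frequency projections for each type of $F_0$.
It then uses a tree selection algorithm and a single tree estimate imported from the twisted paraproduct \cite{Kov12}.
Exponents below $2$ require in addition a fiberwise version of the multi-frequency Calder\'on--Zygmund decomposition from \cite{OT11}.
\item For three arbitrary functions, \cite{ZK17} and \cite{DKT19} give bounds that grow sublinearly with the number of scales.
\item Recent preprints of OpenAI \cite{Ope26a,Ope26b} treat three arbitrary functions at the single point $p_0=p_1=p_2=3$.
The dyadic argument in \cite{Ope26b} telescopes the energy $\tr (M^*M)^{3/2}$ of a matrix $M$ built from two of the functions.
\end{enumerate}
The theorem of \cite{KTZ15} includes exponents arbitrarily close to $1$, and we know of no proof of the full statement besides the original one.
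We adapt the matrix method of \cite{Ope26a,Ope26b} so that it reaches all of these exponents at once.
No Walsh functions, tiles, or exceptional sets appear, and there are no cases to distinguish.
The only tools taken for granted are the weak $(1,1)$ bound for the dyadic maximal function and standard linear algebra.

\subsection{Notation}
All functions are real valued, and all intervals are dyadic subintervals of $[0,1)$.
The left and right halves of $I$ are $I^{1}$ and $I^{-1}$, and $\h_I=1_{I^1}-1_{I^{-1}}$.
We write $\oplus$ for binary addition without carries.
Let $\DI$ consist of the triples $\vec I=(I_0,I_1,I_2)$ of intervals of equal length with $0\in I_0\oplus I_1\oplus I_2$.
For functions $F_0,F_1,F_2$ on $[0,1)^2$ put
\[
\Lambda_{\vec I}:=|I_0|^{-1}\iiint \h_{I_1}(x)F_0(x,y)\h_{I_2}(y)F_1(y,z)\h_{I_0}(z)F_2(z,x)\dif x\dif y\dif z.
\]
The \emph{dyadic triangular Hilbert transform} with coefficients $|\epsilon_{\vec I}|\leq 1$, and its majorant, are
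\[
\Lambda^\epsilon(F_0,F_1,F_2):=\sum_{\vec I\in\DI}\epsilon_{\vec I}\Lambda_{\vec I},
\qquad
\Labs(F_0,F_1,F_2):=\sum_{\vec I\in\DI}|\Lambda_{\vec I}|.
\]

\begin{theorem}\label{thm:main}
Let $1<p_0,p_1,p_2<\infty$ with $1/p_0+1/p_1+1/p_2=1$.
Then for all $F_i\in L^{p_i}([0,1)^2)$ and all $|\epsilon_{\vec I}|\leq1$ we have
\begin{equation}\label{eq:main}
|\Lambda^\epsilon(F_0,F_1,F_2)|\leq\Labs(F_0,F_1,F_2)\lesssim\|F_0\|_{p_0}\|F_1\|_{p_1}\|F_2\|_{p_2}.
\end{equation}
The implied constant depends only on the exponents.
\end{theorem}

The main result of \cite{KTZ15}, Theorem~1.7 there, is this bound for $\Lambda^\epsilon$ when
\[
F_0(x,y)=f(y\oplus(a\circledast x)),\quad a\geq1,
\qquad\text{or}\qquad
F_0(x,y)=f(y)w_{N(y)}(x),
\]
with a constant independent of $a$, $N$, and $\epsilon$.
Here $\circledast$ is multiplication without carries and $w_N$ is a Walsh function.
It assumes $p_0,p_1>2$.
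The condition on $p_0$ is dropped in the second case, and both conditions are dropped in the first case if $a<2$.
All of these statements are contained in Theorem~\ref{thm:main}.
We do not treat the additional restricted weak type estimates with a negative exponent in \cite[\S5]{KTZ15}, nor the continuous form.

In Section~\ref{sec:matrices} we write $\Lambda_{\vec I}$ as the trace of a product of weighted matrices.
In Section~\ref{sec:single} we dominate this trace by two kinds of quadratic terms.
The first kind is summed with a determinant in Section~\ref{sec:det}, and the second with a resolvent in Section~\ref{sec:res}.

Several ideas are borrowed.
The trace notation is from \cite{KTZ15}.
Telescoping for entangled forms goes back to Kova\v{c} \cite{Kov11,Kov12}, who also used it in \cite{Kov14} for a square function like the one in Section~\ref{sec:res}.
Two key devices are from \cite{Ope26a,Ope26b}: joining two matrices into a block row whose two Gram matrices are used alternately, and sorting the terms of a cubic trace by the largest spectral value.
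Our weights take the place of the fiberwise decompositions in \cite{Ber12,KTZ15}.
Step~2 in the proof of Proposition~\ref{prop:resolvent} is modeled on the joint convexity of matrix relative entropy \cite{Lin74}, and Section~\ref{sec:extrapolation} is Richardson extrapolation.
To our knowledge, the weighted determinant and resolvent estimates are new.

\section{Matrix decomposition}\label{sec:matrices}
In this section we reduce Theorem~\ref{thm:main} to one inequality for bounded functions and express that inequality in terms of matrices.

\subsection{Restricted type}
\begin{proposition}\label{prop:restricted}
If $|F_0|,|F_1|,|F_2|\leq1$ and $0<\delta<1$, then
\[
\Labs(F_0,F_1,F_2)\lesssim_\delta\big(\min_i\|F_i\|_1\big)^{1-\delta}\big(\max_i\|F_i\|_1\big)^{\delta}.
\]
\end{proposition}

Theorem~\ref{thm:main} follows from this by the usual interpolation argument, which we recall.
Let $\phi_i$ be the decreasing rearrangement of $|F_i|$ and $c_{i,k}:=\phi_i(2^{k-1})$.
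Cutting $F_i$ along the sets $\{c_{i,k+1}<|F_i|\leq c_{i,k}\}$ gives $F_i=\sum_{k\leq0}c_{i,k}F_{i,k}$ with $|F_{i,k}|\leq1$ and $\|F_{i,k}\|_1\leq2^k$.
The numbers $b_{i,k}:=2^{k/p_i}c_{i,k}$ satisfy $\sum_k b_{i,k}^{p_i}\leq4\|F_i\|_{p_i}^{p_i}$.
Take $2\delta=\min_i1/p_i$, so that $\sum_ik_i/p_i\geq\min k_i+2\delta(\max k_i-\min k_i)$.
Each $\Lambda_{\vec I}$ is an absolutely convergent integral by H\"older's inequality, so we may expand it and obtain
\[
\Labs(F_0,F_1,F_2)\lesssim\sum_{k_0,k_1,k_2}2^{-\delta(\max k_i-\min k_i)}\,b_{0,k_0}b_{1,k_1}b_{2,k_2}.
\]
Applying H\"older's inequality for fixed $k_1-k_0$ and $k_2-k_0$, and then summing over these differences, gives \eqref{eq:main}.

It remains to prove Proposition~\ref{prop:restricted}.
By approximation and Fatou's lemma we may assume that the $F_i$ are constant on dyadic squares of side $2^{-\nu}$.
No constant will depend on $\nu$.
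By cyclic symmetry we may assume $\|F_0\|_1=\min_i\|F_i\|_1>0$.
We put
\[
L:=\max_i\|F_i\|_1/\|F_0\|_1\geq1,
\qquad
m:=L^2\|F_0\|_1(1+2\log L).
\]

\subsection{Traces}
The $4^n$ triples with $|I_0|=2^{-n}$ form \emph{generation} $n$.
Any two intervals of a triple determine the third, so in each generation the squares $I_1\times I_2$ partition $[0,1)^2$, as do $I_2\times I_0$ and $I_0\times I_1$.
The four \emph{children} of $\vec I$ are the triples
\[
(I_0^{rs},I_1^{r},I_2^{s}),\qquad r,s\in\{\pm1\}.
\]
Averages over signs are denoted by $\E_r$ and $\E_s$.
For a function $\Phi$ on triples, let $\E_n\Phi$ be its mean over generation $n$, and let $\Delta\Phi(\vec I)$ be its mean over the children of $\vec I$ minus $\Phi(\vec I)$.
Then
\begin{equation}\label{eq:telescope}
\Sum\,\Phi:=\sum_{n=0}^{\nu-1}\E_n\Phi
\qquad\text{satisfies}\qquad
\Sum\,\Delta\Phi=\E_\nu\Phi-\E_0\Phi.
\end{equation}

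Fix a triple of generation $n\leq\nu$, and let $x\in I_1$, $y\in I_2$, $z\in I_0$.
A step function on a product of two of these intervals is identified with the matrix of its values divided by $2^{\nu-n}$.
With this normalization the product $F_0F_1$ is the function $\fint_{I_2}F_0(x,y)F_1(y,z)\dif y$, and $\|F_0\|_{\HS}^2=\fint_{I_1}\fint_{I_2}F_0^2$.
Functions of one variable act as diagonal matrices, and $*$ denotes the transpose.
We write $\h$ for the Haar function of whichever interval fits its position in a product, and $P_{\pm1}:=(1\pm\h)/2$.
Since $\Lambda_{\vec I}=0$ in the generations $n\geq\nu$, we have
\[
\Labs(F_0,F_1,F_2)=\Sum\,|\tr(\h F_0\h F_1\h F_2)|.
\]

\subsection{Fiberwise weights}
To each triple we attach the weights
\[
u(x):=\max\Big(\frac1L,\max_{J\supseteq I_2}\fint_J|F_0(x,y)|\dif y\Big),
\qquad
v(y):=\max\Big(\frac1L,\max_{J\supseteq I_1}\fint_J|F_0(x,y)|\dif x\Big),
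\]
which take values in $[1/L,1]$, and the matrices
\[
A:=\tfrac14u^{-1/2}F_0v^{-1/2},\qquad B:=Lv^{1/2}F_1,\qquad C:=LF_2u^{1/2}.
\]
The weights commute with $\h$ and cancel in the trace, so
\begin{equation}\label{eq:gauge}
\Labs(F_0,F_1,F_2)=4L^{-2}\,\Sum\,|\tr(\h A\h B\h C)|.
\end{equation}
The setup is invariant under interchanging $x$ and $y$, which swaps $u$ and $v$ and replaces $(A,B,C)$ by $(A^*,C^*,B^*)$.

The Cauchy--Schwarz inequality gives
\[
\Big(\fint\!\!\fint|F_0|\frac{|f(x)g(y)|}{\sqrt{u(x)v(y)}}\Big)^2
\leq\fint\!\!\fint|F_0|\frac{f(x)^2}{u(x)}\cdot\fint\!\!\fint|F_0|\frac{g(y)^2}{v(y)}
\leq\fint f^2\fint g^2.
\]
This proves the first of the following bounds, and the other two are trivial:
\begin{equation}\label{eq:op}
\|A\|_{\op}\leq\tfrac14,\qquad\|B\|_{\op}\leq L,\qquad\|C\|_{\op}\leq L.
\end{equation}
The total size of the weights is measured by
\[
\rho(\vec I):=L^2\fint_{I_1}\Big(u-\frac1L\Big)+L^2\fint_{I_2}\Big(v-\frac1L\Big)\geq0.
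\]
By the weak $(1,1)$ inequality on each fiber, the set of $(x,y)$ at which the weight $u$ of generation $n$ exceeds $t\geq1/L$ has measure at most $\|F_0\|_1/t$.
The same holds for $v$.
Integrating over $1/L\leq t\leq1$ gives $\E_n\rho\leq2L^2\|F_0\|_1\log L$.
Moreover $\|A\|_{\HS}^2\leq L^2\fint\!\fint|F_0|$ and $\|B\|_{\HS}^2\leq L\fint\!\fint|F_1|+\rho$, and similarly for $C$.
Hence
\begin{equation}\label{eq:budget}
\E_n\rho,\quad\E_n\|A\|_{\HS}^2,\quad\E_n\|B\|_{\HS}^2,\quad\E_n\|C\|_{\HS}^2\quad\leq\ m,
\qquad0\leq n\leq\nu.
\end{equation}

We pass from a triple to its child $(I_0^{rs},I_1^r,I_2^s)$ in two moves.
\emph{Restriction} keeps the old weights and produces the following matrices, regarded as acting on the chosen halves:
\begin{equation}\label{eq:restriction}
A_{r,s}=2P_rAP_s,\qquad B_{r,s}=2P_sBP_{rs},\qquad C_{r,s}=2P_{rs}CP_r.
\end{equation}
\emph{Reweighting} then replaces $u,v$ by the weights $u'\geq u$, $v'\geq v$ of the child.
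We define its \emph{cost} as
\[
\kappa:=L^2\fint_{I_1^r}(u'-u)+L^2\fint_{I_2^s}(v'-v).
\]
The mean of $\kappa$ over the four children is $\Delta\rho$, and $\Sum\,\Delta\rho\leq m$ by \eqref{eq:telescope} and \eqref{eq:budget}.

\section{Single triple estimate}\label{sec:single}
The aim of this section is to bound the trace in \eqref{eq:gauge} by expressions that involve only two matrices at a time.
We fix singular value decompositions of $A,B,C$ and use the same ones for their transposes.

\begin{definition}
Let $E,E'$ be two of these matrices for which $E\h E'$ is defined.
Let $(e_j)$ be the orthonormal basis of right singular vectors of $E$, with singular values $\alpha_j$.
Let $(e'_k)$ be the orthonormal basis of left singular vectors of $E'$, with singular values $\beta_k$.
With the orthogonal matrix $H_{jk}:=\langle e_j,\h e'_k\rangle$ and $\omega(t):=t+t^2$ we set
\[
W(E,E'):=\sum_{j,k}\frac{\alpha_j^2\beta_k^2}{\omega(\max(\alpha_j,\beta_k))}H_{jk}^2,
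\]
omitting the terms with $\alpha_j\beta_k=0$.
\end{definition}

Without the denominators this sum equals $\|E\h E'\|_{\HS}^2$.
In particular, \eqref{eq:op} gives
\begin{equation}\label{eq:AA}
\|A^*\h A\|_{\HS}^2\leq W(A^*,A),\qquad\|A\h A^*\|_{\HS}^2\leq W(A,A^*).
\end{equation}

\begin{proposition}\label{prop:trace}
For every triple of generation $n<\nu$ we have
\[
|\tr(\h A\h B\h C)|\leq W(A,B)+W(B,C)+W(C,A)+2\|A\h B\|_{\HS}^2+\|C\h A\|_{\HS}^2.
\]
\end{proposition}
\begin{proof}
Let $\alpha_j,\beta_k,\gamma_l$ be the singular values of $A,B,C$, and let $H,H',H''$ be the orthogonal matrices of the pairs $(A,B)$, $(B,C)$, $(C,A)$.
Then
\[
\tr(\h A\h B\h C)=\sum_{j,k,l}\alpha_j\beta_k\gamma_lH_{jk}H'_{kl}H''_{lj}.
\]
Split the nonzero terms into three groups according to which of $\alpha_j,\beta_k,\gamma_l$ is largest, breaking ties in favor of the earlier letter.

Consider the group in which $\beta_k$ is largest.
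For fixed $k$ the indices $(j,l)$ range over a product set.
Since $\|H''\|_{\op}=1$, their contribution is at most $\beta_kU_kV_k$ in absolute value, where
\[
U_k^2:=\sum_{j:\alpha_j\leq\beta_k}\alpha_j^2H_{jk}^2,
\qquad
V_k^2:=\sum_{l:\gamma_l\leq\beta_k}\gamma_l^2(H'_{kl})^2.
\]
For $\beta>0$ we have $\omega(\beta)\leq\beta^2/\omega(\beta)+2\beta^2$, and therefore
\[
2\beta UV\leq\omega(\beta)U^2+\frac{\beta^2}{\omega(\beta)}V^2\leq\frac{\beta^2}{\omega(\beta)}(U^2+V^2)+2\beta^2U^2.
\]
Summing in $k$ bounds this group by $\frac12W(A,B)+\frac12W(B,C)+\|A\h B\|_{\HS}^2$.

The other two groups are estimated in the same way.
If $\alpha_j$ is largest, we form $U$ from $H$ and $V$ from $H''$, and get $\frac12W(A,B)+\frac12W(C,A)+\|A\h B\|_{\HS}^2$.
If $\gamma_l$ is largest, we form $U$ from $H''$ and $V$ from $H'$, and get $\frac12W(C,A)+\frac12W(B,C)+\|C\h A\|_{\HS}^2$.
\end{proof}

\section{Determinants and summation over scales}\label{sec:det}
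We now sum the terms $W$.
The two matrices that meet at an interval are joined into a block row $M=(M_1\ \ M_2)$, namely
\[
(A\ \ C^*)\text{ at }I_1,\qquad(A^*\ \ B)\text{ at }I_2,\qquad(B^*\ \ C)\text{ at }I_0.
\]
Recall that, on positive semidefinite matrices, $S\mapsto\log\det(1+S)$ is increasing and concave, and
\begin{equation}\label{eq:lipschitz}
\log\det(1+S+S')\leq\log\det(1+S)+\tr S'.
\end{equation}

\begin{proposition}\label{prop:det}
For each of the three block rows and all $a,b\in\{1,2\}$ we have
\[
\Sum\,W(M_a^*,M_b)\lesssim m\log(2L).
\]
\end{proposition}
\begin{proof}
Fix $t>0$ and let
\[
\Psi(M):=\log\det(1+t^{-2}MM^*)=\log\det(1+t^{-2}M^*M).
\]
Then $0\leq\Psi(M)\leq t^{-2}\|M\|_{\HS}^2$.

\emph{Step 1: restriction.}
Label the children so that $s$ is the sign at the interval under consideration and $r,rs$ are the other two signs.
By \eqref{eq:restriction} the restricted row is $M_{r,s}=2P_s(M_1P_r\ \ M_2P_{rs})$, so
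\[
\E_rM_{r,s}M_{r,s}^*=2P_sMM^*P_s.
\]
Concavity, followed by a switch to the other Gram matrix, gives
\[
\E_r\Psi(M_{r,s})\leq\Psi(\sqrt2P_sM)=\log\det\big(1+t^{-2}(M^*M+sM^*\h M)\big).
\]
The right-hand side equals $\Psi(M)+\log\det(1+sK)$, where
\[
K:=(t^2+M^*M)^{-1/2}M^*\h M(t^2+M^*M)^{-1/2}
\]
is symmetric with $\|K\|_{\op}<1$.
Averaging in $s$ we obtain
\[
\E_s\E_r\Psi(M_{r,s})-\Psi(M)\leq\tfrac12\log\det(1-K^2)\leq-\tfrac12\|K\|_{\HS}^2.
\]
Let $D$ be the block diagonal part of $t^2+M^*M$.
Then $t^2+M^*M\leq2D$, and hence $\|D^{-1/2}M^*\h MD^{-1/2}\|_{\HS}\leq2\|K\|_{\HS}$.
Keeping only the $(a,b)$ block, we find
\[
4\|K\|_{\HS}^2\geq\Gamma_t:=\sum_{j,k}\frac{\alpha_j^2\beta_k^2}{(t^2+\alpha_j^2)(t^2+\beta_k^2)}H_{jk}^2,
\]
where $\alpha_j,\beta_k,H$ are as in the definition of $W(M_a^*,M_b)$.

\emph{Step 2: reweighting.}
We claim that reweighting raises $\Psi$ by at most $t^{-2}\kappa$.
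At $I_0$ the matrix $MM^*=B^*B+CC^*$ grows by a positive semidefinite matrix of trace at most $\kappa$, so \eqref{eq:lipschitz} applies.
At $I_2$ we first raise $u$.
This decreases $MM^*=A^*A+BB^*$, and hence $\Psi$.
Next we raise $v$ and look at
\[
M^*M=\begin{pmatrix}AA^*&AB\\(AB)^*&B^*B\end{pmatrix}.
\]
The block $AB$ does not depend on $v$, the block $AA^*$ decreases, and $B^*B$ grows by a positive semidefinite matrix of trace at most $\kappa$.
The claim follows from monotonicity and \eqref{eq:lipschitz}.
The row at $I_1$ is symmetric to the row at $I_2$.

\emph{Step 3: summation.}
We have shown that $\Gamma_t/8\leq-\Delta\Psi+t^{-2}\Delta\rho$.
By \eqref{eq:telescope} and \eqref{eq:budget},
\[
\Sum\,\Gamma_t\leq8(\E_0\Psi+t^{-2}m)\leq24\,t^{-2}m.
\]
If $\sigma=\max(\alpha,\beta)\in(0,L]$, then integration over $[\sigma,2\sigma]$ alone shows
\[
\int_0^{2L}\frac{t\min(t,1)}{(t^2+\alpha^2)(t^2+\beta^2)}\dif t\geq\frac{\min(\sigma,1)}{25\sigma^2}\geq\frac1{25\,\omega(\sigma)}.
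\]
All singular values are at most $L$ by \eqref{eq:op}, so
\[
\Sum\,W(M_a^*,M_b)\leq25\int_0^{2L}t\min(t,1)\,\Sum\,\Gamma_t\dif t\leq600\,m\,(1+\log(2L)).\qedhere
\]
\end{proof}

\section{Resolvents and the full range of exponents}\label{sec:res}
It remains to sum $\|A\h B\|_{\HS}^2$ and its mirror image $\|C\h A\|_{\HS}^2$.
A direct comparison with $W(A,B)$ would lose a factor $L^2$, whereas we can afford only a small power of $L$.
We first estimate a perturbed quantity and then remove the perturbation.

\subsection{A perturbed square function}
For $0\leq\theta\leq1$ let $R_\theta:=(1-\theta A^*A)^{-1}$.

\begin{proposition}\label{prop:resolvent}
For $0<\theta\leq1$ we have
\[
\Sum\,\|A\h R_\theta B\|_{\HS}^2\lesssim\theta^{-1}m\log(2L).
\]
\end{proposition}
\begin{proof}
For any matrices $A,B$ of compatible sizes with $\|A\|_{\op}\leq1/2$ put
\begin{equation}\label{eq:energy}
\En(A,B):=\max_G\big(\theta\|AG\|_{\HS}^2-\|G-B\|_{\HS}^2\big)=\tr\big(BB^*(R_\theta-1)\big).
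\end{equation}
The maximum is attained at $G=R_\theta B$, and $0\leq\En(A,B)\leq\|B\|_{\HS}^2$.
By \eqref{eq:op} and \eqref{eq:restriction} the condition on the norm holds throughout the argument.
We will show
\begin{equation}\label{eq:increment}
\Delta\En\geq\theta\|A\h R_\theta B\|_{\HS}^2-2W(B,B^*)-16W(A^*,A)-\Delta\rho.
\end{equation}
The proposition follows on applying $\Sum$, by \eqref{eq:telescope}, \eqref{eq:budget}, and Proposition~\ref{prop:det}.

\emph{Step 1: restriction in $y$.}
Let $A_s:=\sqrt2AP_s$ and $B_s:=\sqrt2P_sB$.
With $G=R_\theta B$, use $G_s:=\sqrt2P_sG$ as a competitor for $\En(A_s,B_s)$.
Since $A_sG_s=AG+sA\h G$ and $\E_s\|G_s-B_s\|_{\HS}^2=\|G-B\|_{\HS}^2$, we get
\[
\E_s\En(A_s,B_s)\geq\En(A,B)+\theta\|A\h R_\theta B\|_{\HS}^2.
\]

\emph{Step 2: restriction in $x$ and $z$.}
Consider the symmetric matrices
\[
T:=\theta A^*A,\qquad\dot T:=\theta A^*\h A,\qquad X:=BB^*,\qquad\dot X:=B\h B^*.
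\]
If $Y$ is one of these four, write $Y_s:=2P_sYP_s$, regarded as a matrix on $I_2^s$.
Then $\theta A_s^*A_s=T_s$ and $B_sB_s^*=X_s$, while
\[
\theta A_{r,s}^*A_{r,s}=T_s+r\dot T_s,\qquad B_{r,s}B_{r,s}^*=X_s+rs\dot X_s.
\]
Fix $s$ and let $Q:=(1-T_s)^{-1}$, $Q_r:=(1-T_s-r\dot T_s)^{-1}$, and $Z^{(s)}:=Q\dot T_sQ$.
Since $0\leq T_s\leq1/8$ we have $Q^2\leq2$, and so $Q_r\geq1\geq Q^2/2$.
The resolvent identity, applied twice, gives
\[
Q_r=Q+rQ\dot T_sQ+Q\dot T_sQ_r\dot T_sQ\geq Q+rZ^{(s)}+\tfrac12(Z^{(s)})^2.
\]
Take the trace against the positive semidefinite matrix $X_s+rs\dot X_s$ and average in $r$.
By \eqref{eq:energy} this yields
\[
\E_r\En(A_{r,s},B_{r,s})\geq\En(A_s,B_s)+s\tr(\dot X_sZ^{(s)})+\tfrac12\tr\big(X_s(Z^{(s)})^2\big).
\]
The average in $s$ of the last two terms is $\tr(\dot XZ)+\frac12\tr(XZ^2)$, where $Z$ is the symmetric block diagonal matrix with blocks $Z^{(1)}$ and $-Z^{(-1)}$.

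In the basis of left singular vectors of $B$, the matrix $X$ is diagonal with entries $\beta_j^2$, and $\dot X_{jk}=\beta_j\beta_kH_{jk}$ with $H$ as in the definition of $W(B,B^*)$.
Completing the square in each entry of $Z$ gives
\begin{align*}
\tr(\dot XZ)+\tfrac12\tr(XZ^2)+\|Z\|_{\HS}^2
&=\sum_{j,k}\Big(\dot X_{jk}Z_{jk}+\frac{\beta_j^2+\beta_k^2+4}{4}Z_{jk}^2\Big)\\
&\geq-\sum_{j,k}\frac{\beta_j^2\beta_k^2H_{jk}^2}{\beta_j^2+\beta_k^2+4}\geq-2W(B,B^*).
\end{align*}
Also $\|Z\|_{\HS}^2\leq16\|\dot T\|_{\HS}^2\leq16W(A^*,A)$, by $Q^2\leq2$ and \eqref{eq:AA}.
Thus
\[
\E_s\E_r\En(A_{r,s},B_{r,s})\geq\E_s\En(A_s,B_s)-2W(B,B^*)-16W(A^*,A).
\]

\emph{Step 3: reweighting.}
We claim that reweighting lowers $\En$ by at most $\kappa$.
Work on a child, with the old weights $u,v$.
Substituting $G=Lv^{1/2}g$ in \eqref{eq:energy} gives
\begin{equation}\label{eq:unweighted}
\En=L^2\max_g\Big(\frac\theta{16}\|u^{-1/2}F_0g\|_{\HS}^2-\|v^{1/2}(g-F_1)\|_{\HS}^2\Big),
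\end{equation}
and the maximizer $g=g(y,z)$ solves
\[
g=F_1+\frac\theta{16}v^{-1}F_0^*u^{-1}F_0g.
\]
On the child we have $\fint|F_0|\dif y\leq2u$ and $\fint|F_0|\dif x\leq2v$.
Hence $\|g-F_1\|_\infty\leq\frac14\|g\|_\infty$ for the supremum norms of these functions.
Since $|F_1|\leq1$, it follows that pointwise
\[
|g|\leq\tfrac43,\qquad|g-F_1|\leq\tfrac13,\qquad|F_0g|\leq\tfrac83u.
\]
Use the same $g$ as a competitor in \eqref{eq:unweighted} with the new weights $u',v'$.
The value drops by at most
\[
L^2\fint\frac49\Big(\frac1u-\frac1{u'}\Big)u^2+L^2\fint\frac19(v'-v)\leq\kappa.
\]
This proves the claim, and the three steps together give \eqref{eq:increment}.
\end{proof}

\subsection{Extrapolation to $\theta=0$}\label{sec:extrapolation}
\begin{proof}[Proof of Proposition~\ref{prop:restricted}]
Fix an integer $d>1/\delta$ and let $\theta:=L^{-1/d}/d$, so that $d\theta\leq1$ and $d!\,\theta^d\leq1/L$.
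We apply the partial fraction identity
\[
\sum_{j=0}^d(-1)^j\binom dj\frac1{1-jt}=\frac{d!\,(-t)^d}{(1-t)(1-2t)\cdots(1-dt)}
\]
to $t=\theta A^*A$ and multiply by $A\h$ on the left and by $B$ on the right:
\[
A\h B+\sum_{j=1}^d(-1)^j\binom djA\h R_{j\theta}B
=d!\,(-\theta)^d\,(A\h A^*)\,A(A^*A)^{d-1}R_\theta R_{2\theta}\cdots R_{d\theta}\,B.
\]
By \eqref{eq:op}, the product between $(A\h A^*)$ and $B$ has operator norm at most $1$, and $\|B\|_{\op}\leq L$.
So the right-hand side has Hilbert--Schmidt norm at most $\|A\h A^*\|_{\HS}$.
Together with \eqref{eq:AA} this gives
\[
\|A\h B\|_{\HS}^2\lesssim_dW(A,A^*)+\sum_{j=1}^d\|A\h R_{j\theta}B\|_{\HS}^2.
\]
Propositions~\ref{prop:det} and~\ref{prop:resolvent} now imply
\[
\Sum\,\|A\h B\|_{\HS}^2\lesssim_dL^{1/d}m\log(2L).
\]
Interchanging $x$ and $y$ gives the same bound for $\|A^*\h C^*\|_{\HS}^2=\|C\h A\|_{\HS}^2$.
From \eqref{eq:gauge} and Propositions~\ref{prop:trace} and~\ref{prop:det} we conclude
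\[
\Labs(F_0,F_1,F_2)\lesssim_dL^{-2+1/d}m\log(2L)\lesssim\|F_0\|_1L^{1/d}\log^2(2L)\lesssim_\delta\|F_0\|_1L^\delta.
\]
This is the required estimate, and it completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Known special cases}
We record how two further known results follow from Theorem~\ref{thm:main}.

\subsection{The form on the quadrant}
Both sides of \eqref{eq:main} scale in the same way under dilation by a power of $2$.
By monotone convergence, the theorem therefore extends to functions on $[0,\infty)^2$ and to triples of dyadic intervals of all lengths.
At $p_0=p_1=p_2=3$ this is the main estimate of \cite{Ope26b}, apart from the value of the constant.

\subsection{Modulated Haar multipliers}
Let $H^\epsilon f:=\sum_I\epsilon_I|I|^{-1}\langle f,\h_I\rangle\h_I$ be a finite sum with $|\epsilon_I|\leq1$.
As in \cite[Appendix~A.1]{KTZ15}, take $\epsilon_{\vec I}=\epsilon_{I_0}$ and
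\[
F_0(x,y)=f(x\oplus y),\qquad F_1(y,z)=g_1(z)w_{N(z)}(y),\qquad F_2(z,x)=g_2(z)w_{N(z)}(x).
\]
On $I_1\times I_2$ we have $\h_{I_1}(x)\h_{I_2}(y)=\h_{I_0}(x\oplus y)$, so
\[
\Lambda^\epsilon(F_0,F_1,F_2)=\int_0^1H^\epsilon(w_{N(z)}f)(z)\,g_1(z)g_2(z)\dif z.
\]
Theorem~\ref{thm:main} with exponents $(p,2p',2p')$ then gives the Carleson-type bound
\[
\big\|\sup_N|H^\epsilon(w_Nf)|\big\|_p\lesssim_p\|f\|_p,\qquad1<p<\infty.
\]

\end{document}
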